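# Uniqueness of maximal amenable extensions in hyperbolic group and free quantum group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the von Neumann algebra of any hyperbolic group, and the free quantum group factor $\mathcal L(\mathbb FO_N)$ for any $N\ge3$, have the Peterson–Thom property: a diffuse amenable subalgebra lies in a unique maximal amenable one. We attach to each diffuse subalgebra a finite projection in a boundary algebra, and compare these projections by means of a counting theorem for quantum Markov chains. No random matrices are used.

## Introduction

This article deals with two families of tracial von Neumann algebras. The first consists of the algebras $\mathcal L(\Gamma)$ of Gromov hyperbolic groups. The second consists of the factors $\mathcal L(\mathbb FO_N)$, $N\ge 3$, of Wang's orthogonal free quantum groups [Wan95]. These are generated by the self-adjoint entries of a universal orthogonal $N\times N$ matrix, in the GNS representation of the Haar trace. Both families resemble the free group factors, for instance by being solid [Oza04, VV07], although $\mathcal L(\mathbb FO_N)$ is not a free group factor [BV18].

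Their maximal amenable subalgebras have mostly been studied one example at a time. The generator and radial MASAs of free group factors were treated in [Pop83] and [CFRW10], and subalgebras coming from subgroups of hyperbolic groups in [BC15]. Vergnioux and Wang [VW24] proved that the radial MASA of $\mathcal L(\mathbb FO_N)$ is maximal amenable for large $N$.

Peterson and Thom [PT11] conjectured a general principle: in a free group factor, a diffuse amenable subalgebra has a unique maximal amenable extension. Hayes [Hay22] reduced this to a problem on random matrices, which was solved in [BeC22] and [BoC23]. The result passes to the group algebras that have since been identified with free group factors, see [Shl26]. The method depends on random matrix models and does not apply to a general hyperbolic group. For these groups the statement is Conjecture 5.7 of [ACFI26], where absorption is proved for the subalgebras coming from maximal amenable subgroups.

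We prove this conjecture together with its quantum counterpart. All subalgebras are unital von Neumann subalgebras.

**Theorem A.** *Let $M=\mathcal L(\Gamma)$ with $\Gamma$ hyperbolic, or $M=\mathcal L(\mathbb FO_N)$ with $N\ge3$. Any family of amenable subalgebras of $M$ with diffuse intersection generates an amenable subalgebra. In particular, every diffuse amenable subalgebra is contained in a unique maximal amenable subalgebra.*

**Corollary B.** *Let $P\subset M$ be maximal amenable. Then $P$ contains every amenable subalgebra $Q$ such that $Q\cap P$ is diffuse, and every unitary $v$ such that $vPv^*\cap P$ is diffuse.*

*Proof.* The first assertion follows from Theorem A. Applied to $vPv^*$, it shows that $v$ normalizes $P$. Then $P$ and $v$ generate an amenable algebra. ∎

This applies to the radial MASA for the values of $N$ covered by [VW24]. We do not compute the maximal amenable extension of that MASA for the remaining values.

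Our model is the argument for subgroups: an infinite amenable subgroup of $\Gamma$ has two ends in the boundary, and shares them with all its infinite subgroups. There are three ingredients:

1. a finite projection $z_B$ in a boundary algebra, which plays the role of the set of ends of a diffuse subalgebra $B$;
2. a bound on the number of directions from which the geodesics attached to an amenable algebra $Q$ can reach a given point;
3. the equality $z_B=z_Q$ for $B\subset Q$ diffuse and abelian.

Step (1) occupies Sections 2 and 3. The use of central states on the boundary goes back to [Oza04, BC15]. Our main tool is an asymptotic form of the Cotlar identity of Mei and Ricard [MR17]. The picture of two ends is close to the duplicity of boundary realizations studied in [HKS22].

Step (2) is the core of the proof. Its classical form is the counting argument of Burton and Keane [BK89]: a finite forest has no more branch points than leaves. The analogue of Theorem A for measured equivalence relations is due to Bowen [Bow18]. In a von Neumann algebra the geodesics are superposed and cannot be counted directly. In Section 4 we prove a substitute for quantum Markov chains. It uses a functional of Carlen and Lieb [CL08], the modular averaging familiar from the theory of recovery maps [JRSWW18], and an energy estimate in the spirit of [KV86]. Section 5 applies it to the geodesic flow.

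Step (3) and the proof of Theorem A are in Section 6.

## 1. Preliminaries

Let $M$ be as in Theorem A, with trace $\tau$, GNS space $H$ and conjugation $J$. Scalar products are linear on the right, and $\omega$ is a free ultrafilter on $\mathbb N$. By [Con76], an amenable subalgebra $Q\subset M$ is hyperfinite and has a *hypertrace*, that is, a $Q$-central state on $B(H)$ extending $\tau$.

Let $p_k$ be the projection onto the elements of length $k$ and let $\mathcal A=\bigoplus_kp_kH$, a dense $*$-subalgebra of $M$. We write $\lambda(x)$ for left multiplication when it has to be distinguished from the vector $x\in H$. For $x\in p_kH$ we have $p_m\lambda(x)p_l=0$ if $|m-l|>k$, and

$$\|p_m\lambda(x)p_l\|\le C\|x\|_2. \tag{1.1}$$

This is proved in [OR05] for hyperbolic groups, and follows from (1.3) below for $\mathbb FO_N$.

Let $T\in B(H)$ satisfy $p_mTp_l=0$ for $|m-l|$ large. For $x\in\mathcal A$ put $\theta_T(x)=T\lambda(x)-\lambda(Tx)$. We call $T$ *Hölder* if there are $C$ and $\epsilon<1$ such that
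$$\|p_m\theta_T(x)p_l\|\le C\epsilon^{k+m-l}\|x\|_2\qquad(x\in p_kH).$$
Since $\theta_{TT'}(x)=T\theta_{T'}(x)+\theta_T(T'x)$, the Hölder operators form an algebra. It contains $\lambda(\mathcal A)$.

**Notation 1.1.** Given a finite alphabet, $\mathcal F$ is the Hilbert space with orthonormal basis $(e_w)$ indexed by words, and $\ell_ve_w=e_{vw}$. For $R\ge1$ and $X\in B(\mathcal F)$ we put
$$S_R=R^{-1/2}\sum_{R\le|v|<2R}e_v\otimes\ell_v^*,\qquad X^{[R]}=S_R^*(X\otimes1)S_R=\frac1R\sum_{R\le|v|,|v'|<2R}X_{v,v'}\,\ell_v\ell_{v'}^*.$$
The operator $\phi_R=1-1^{[R]}$ is a finitely supported function of the length. It takes values in $[0,1]$, equals $1$ at $0$, and has increments at most $1/R$.

In each of our two cases we now define an alphabet, an isometry $\iota:H\to\mathcal F$, operators $t_\alpha\in B(H)$ with $\sum_\alpha t_\alpha^*t_\alpha=1-p_0$, and a $*$-algebra $\mathcal T_0\subset B(H)$. We write $t_w=t_{w_1}\cdots t_{w_n}$, and $\mathcal T$ for the norm closure of $\mathcal T_0$.

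*Hyperbolic groups.* The alphabet is an ordered finite symmetric generating set. Let $w(g)$ be the geodesic word for $g$ that is lexicographically smallest when read from right to left. These *normal* words are closed under taking subwords. They form a regular language [E+92, Theorem 3.4.5 and Corollary 2.5.2].

Put $\iota\delta_g=e_{w(g)}$. Put $t_\alpha\delta_y=\delta_{\alpha y}$ if $w(y^{-1})$ ends with $\alpha$, and $t_\alpha\delta_y=0$ otherwise. The algebra $\mathcal T_0$ is generated by $\lambda(\Gamma)$ and the functions $f$ satisfying $|f(g)-f(g')|\le C\epsilon^{(g|g')}$ for some $C$ and $\epsilon<1$, where $(g|g')$ is the Gromov product. These functions are dense in $C(\bar\Gamma)$, where $\bar\Gamma$ is the Gromov compactification.

*Free quantum groups.* We use the representation theory recalled in [VW24, Section 1]. Let $q+q^{-1}=N$ with $q<1$. Let $P_k$ be the Jones–Wenzl projection onto $H_k\subset(\mathbb C^N)^{\otimes k}$, and $d_k=\dim H_k$.

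The alphabet is the set of matrix units of $M_N(\mathbb C)$, so that $\mathcal F=\bigoplus_k M_N(\mathbb C)^{\otimes k}$ with the Hilbert–Schmidt norm. We use the isometry $\iota:u_k(X)\mapsto d_k^{-1/2}X$ to regard $H$ as a subspace of $\mathcal F$. Then $p_kH$ is the range of $\mathsf P_k:X\mapsto P_kXP_k$. By [VV07, Lemma A.4],

$$\|(\mathsf P_{a+b}\otimes1)(1\otimes\mathsf P_{b+c})-\mathsf P_{a+b+c}\|\le Cq^b. \tag{1.2}$$

Put $t_\alpha=\ell_\alpha^*|_H$, $s_\alpha=t_\alpha^*$ and $s_v=s_{v_1}\cdots s_{v_n}$. Let $k=i+a$, $l=a+j$ and $m=i+j$. For $x\in p_kH$ and $y\in p_lH$, the product formula [VW24, (1.4)] reads

$$p_m(xy)=c(i,a,j)\,\mathsf P_m\sum_{|v|=i,\,|w|=a}x_{vw}\,e_v\otimes t_wy. \tag{1.3}$$

Here $c(i,a,j)=\sqrt{d_kd_ld_m}/\Theta$, where
$$\Theta=\frac{[i]_q!\,[a]_q!\,[j]_q!\,[i+a+j+1]_q!}{[k]_q!\,[l]_q!\,[m]_q!}$$
is the theta-net [BrC18, (6)]. With $\mathsf q_n=\prod_{r=1}^n(1-q^{2r})$ and $\mathsf b_n=\mathsf q_n\sqrt{1-q^{2n+2}}$, this gives

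$$c(i,a,j)=\frac{\mathsf b_k\mathsf b_l\mathsf b_m}{\sqrt{1-q^2}\;\mathsf q_i\mathsf q_a\mathsf q_j\mathsf q_{i+a+j+1}}. \tag{1.4}$$

The algebra $\mathcal T_0$ is generated by the $t_\alpha$, the $s_\alpha$, and the functions of the length that converge exponentially fast at infinity. Toeplitz algebras of this kind are studied in [HN24].

**Proposition 1.2.** *In both cases the following hold.*

1. *The algebra $\mathcal T_0$ contains $\lambda(\mathcal A)$ and consists of Hölder operators.*
2. *For $T,S\in\mathcal T_0$, the norm $\|[T,JSJ]p_k\|$ decays exponentially in $k$.*
3. *The algebra $\mathcal T$ is nuclear.*
4. *There is $\kappa>0$ such that, for $T\in\mathcal T_+$, $\varepsilon>0$ and all large $R$, we have $\iota^*(\iota T\iota^*)^{[R]}\iota\ge\kappa T-\varepsilon$ modulo compact operators.*

*Proof.* It suffices to check (1) and (2) on generators. Note that $[T,J\lambda(y)J]x=\theta_T(x)y^*$. Hence (1) implies (2) when $S\in\lambda(\mathcal A)$, and by symmetry when $T\in\lambda(\mathcal A)$.

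*Hyperbolic groups.* We have $\theta_f(x)\delta_y=\sum_gx_g(f(gy)-f(g))\delta_{gy}$ and $2(gy|g)=|g|+|gy|-|y|$. So (1) follows from (1.1) applied to the absolute values of the coefficients of $x$. Then (2) follows, since $[f,Jf'J]=0$. The action of $\Gamma$ on $\bar\Gamma$ is amenable [BO08, Theorem 5.3.15]. This gives (3), and also shows that $\Gamma$ has property A.

For (4) we may assume that $T=\sum_{a\in F}f_a\lambda(a)$ is a positive element of $\mathcal T_0$. Let $Y_g$ be the set of elements represented by the suffixes of $w(g)$ obtained by deleting $n$ letters, $R\le n<2R$. The $(g,g')$ entry of $\iota^*(\iota T\iota^*)^{[R]}\iota$ is
$$\frac1R\sum_{y\in Y_g\cap Y_{g'}}f_{gg'^{-1}}(gy^{-1}).$$
Since $(gy^{-1}|g)\ge R$, this operator differs by $o(1)$ in norm from the Schur product $k_R\circ T$, where $k_R(g,g')=|Y_g\cap Y_{g'}|/R$.

Let $B_r$ be the ball of radius $r$, and suppose that triangles are $\delta$-slim. Assume $R>r+\delta$ and $|g_0|\ge 2R+r$. For $g\in B_rg_0$, the set $Y_g^{-1}$ has $R$ elements. It lies within distance $\delta$ of the last $3R$ steps of a fixed geodesic from $e$ to $g_0^{-1}$. So the union of these $Y_g$ has at most $R/\kappa$ elements, where $\kappa=1/(4|B_\delta|)$.

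The unit vectors $R^{-1/2}1_{Y_g}$ therefore have a common scalar product, at least $\kappa^{1/2}$, with the normalized indicator of this union. Hence $k_R-\kappa$ is positive definite on $B_rg_0$. By Schur's theorem, $Z=(k_R-\kappa)\circ T$ is positive on $\ell^2(B_rg_0)$.

Property A provides $r$ and real functions $\psi_x$ supported in $B_rx$, with $\sum_x\psi_x^2=1$, such that $\sum_x\psi_x(g)\psi_x(g')$ is as close to $1$ as we wish for $gg'^{-1}\in F$. Then $Z$ is close to $\sum_x\psi_xZ\psi_x$, uniformly in $R$. For large $R$, all but finitely many terms of this sum are positive. This proves (4).

*Free quantum groups.* By (1.3), $\lambda(e_\alpha)=s_\alpha\phi+t_\alpha\phi'$, where $\phi,\phi'$ are invertible functions of the length in $\mathcal T_0$. So $\lambda(\mathcal A)\subset\mathcal T_0$. Such functions are Hölder, because $p_m\theta_\phi(x)p_l=(\phi(m)-\phi(k))p_m\lambda(x)p_l$.

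Let $Z\in p_iH\otimes p_jH$ be the sum in (1.3), with $i\ge1$. Then
$$p_{m-1}\theta_{t_\alpha}(x)y=c(i,a,j)\,\ell_\alpha^*\mathsf P_mZ-c(i-1,a,j)\,\ell_\alpha^*(1\otimes\mathsf P_{m-1})Z.$$
This is $O(q^i)\|x\|_2\|y\|_2$ by (1.2) and (1.4). Hence $t_\alpha$ is Hölder, and so is $s_\alpha$. This proves (1). For (2), take $T$ homogeneous for the length and separate $[T,J\lambda(e_\alpha)J]$ into its two homogeneous components.

Let $\iota_n$ be the inclusion of $\bigoplus_{k\ge n}p_kH$ into $p_nH\otimes H$, extended by zero. Then $\iota_nt_\alpha=(t_\alpha\otimes1)\iota_{n+1}$, and $\|\iota_{n+1}s_\alpha-(s_\alpha\otimes1)\iota_n\|\le Cq^n$ by (1.2). On $H$ we have $S_R=R^{-1/2}\sum_{R\le n<2R}\iota_n$. Checking on generators, we obtain

$$\|S_RT-(T\otimes1)S_R\|\to0\qquad(T\in\mathcal T). \tag{1.5}$$

This gives (4) with $\kappa=1$. It also gives $T=\lim_R\big(S_R^*(T\otimes1)S_R+\phi_R^{1/2}T\phi_R^{1/2}\big)$. These maps factor through matrix algebras and take values in $\mathcal T$, which proves (3). ∎

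## 2. The Boundary Algebra

For $x\in H$ and $S\in\mathcal T$ we write $x\cdot S=JS^*Jx$. The next lemma is our form of the Cotlar identity.

**Lemma 2.1.** *For $T,S\in\mathcal T_0$, the map $\mathcal C(x)=\theta_T(x)S-\theta_T(x\cdot S)$ extends to a compact map $H\to\mathcal T$.*

*Proof.* Put $\theta'(x)=\theta_{S^*}(x^*)^*=\lambda(x)S-\lambda(x\cdot S)$. Expanding both sides shows that
$$\mathcal C(x)=T\theta'(x)-\theta'(Tx)+\lambda\big(T(x\cdot S)-(Tx)\cdot S\big).$$
Let $x\in p_kH$. If $m\ge l$, the definition of $\mathcal C$ gives $\|p_m\mathcal C(x)p_l\|\le C\epsilon^k\|x\|_2$. If $m\le l$, the second expression gives the same bound, using Proposition 1.2(2). Only $O(k+1)$ diagonals occur, so $\|\mathcal C(x)\|\le C(k+1)\epsilon^k\|x\|_2$. ∎

A representation of $\mathcal T$ is *normal* if its restriction to $\mathcal A$ extends to a normal representation of $M$. A vector $\zeta$ is *bounded* if $x\mapsto x\zeta$ extends to a bounded operator $V_\zeta$ on $H$. In any representation, the closure of the set of bounded vectors is the largest subspace on which $\mathcal A$ acts normally.

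**Lemma 2.2.** *This subspace is invariant under $\mathcal T$.*

*Proof.* Let $S\in\mathcal T_0$, and take $T=S^*$ in Lemma 2.1:
$$S^*\lambda(x)S=\mathcal C(x)+\lambda(S^*x)S+S^*\lambda(x\cdot S)-\lambda(S^*(x\cdot S)).$$
For bounded $\zeta$ this gives $|(S\zeta\mid xS\zeta)|\le C\|x\|_2$. So the functional of $S\zeta$ on $\mathcal A$ is normal. ∎

Let $\mathcal B$ be the direct summand of $\mathcal T^{**}$ corresponding to the normal representations. It is injective and contains $M$. By Lemma 2.2, a positive functional on $\mathcal T$ that is dominated by a multiple of $\tau$ on $\mathcal A$ extends normally to $\mathcal B$. For a vector $\zeta$ in a normal representation we define $\beta_\zeta\in L^1(M)_+$ by $(\zeta\mid x\zeta)=\tau(\beta_\zeta x)$. Thus $\zeta$ is bounded exactly when $\beta_\zeta\in M$.

A *null sequence* is a norm bounded sequence $x=(x_n)$ in $M$ converging weakly to $0$. For such a sequence and $\beta\in M_+$ we put
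$$\varphi_x(T)=\lim_\omega(x_n\mid Tx_n),\qquad\varphi_{x,\beta}(T)=\lim_\omega(x_n\beta\mid Tx_n).$$
If $(y_n)$ is bounded in $M$ and $b\in M$, then
$$\lim_\omega(y_n\mid T(x_nb))=\lim_\omega(y_nb^*\mid Tx_n).$$
Indeed, this holds for $b\in\mathcal A$ by Proposition 1.2(2), and both sides are continuous in $\|b\|_2$. Two consequences will be used.

- We have $\varphi_{x,\beta}=\varphi_{x\beta^{1/2}}$. So $\varphi_{x,\beta}$ is positive, additive in $\beta$, and at most $\|\beta\|\varphi_x$.
- If all $x_n$ commute with a subalgebra $B$, then $\varphi_x$ is a $B$-central functional on $\mathcal B$.

**Lemma 2.3.** *In a normal representation, let $T\in\mathcal T_0$, let $x$ be a null sequence, and let $\eta_n$ be vectors with $\sup_n\|V_{\eta_n}\|<\infty$. The formula*
$$\Lambda(\zeta)=\lim_\omega(\eta_n\mid TV_\zeta x_n-V_\zeta Tx_n),\qquad\zeta\text{ bounded},$$
*extends to a continuous linear form. For $S_1,\dots,S_r\in\mathcal B$ and bounded vectors $\zeta_1,\dots,\zeta_r$,*
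$$\Big|\Lambda\Big(\sum_jS_j\zeta_j\Big)\Big|\le2\|T\|\,\lim_\omega\|\eta_n\|\;\Big\|\sum_jV_{\zeta_j}V_{\zeta_j}^*\Big\|^{1/2}\varphi_{x^*}\Big(\sum_jS_jS_j^*\Big)^{1/2}.$$

*Proof.* The $n$-th term equals $(\eta_n\mid Tx_n\zeta)-(V_{\eta_n}JTx_n\mid\zeta)$, which proves continuity. By Kaplansky's theorem we may assume $S_j\in\mathcal T_0$. For bounded $\eta,\zeta$ and $y\in\mathcal A$, the definition of $\mathcal C$ gives
$$(\eta\mid TyS\zeta)-(V_\eta JTy\mid S\zeta)=(\eta\mid(TV_\zeta-V_\zeta T)(y\cdot S))+(\eta\mid\mathcal C(y)\zeta).$$
This extends to $y\in M$ by strong approximation. Since $\|\mathcal C(x_n)\|\to0$, we obtain
$$\Lambda\Big(\sum_jS_j\zeta_j\Big)=\lim_\omega\sum_j(\eta_n\mid(TV_{\zeta_j}-V_{\zeta_j}T)(x_n\cdot S_j)).$$
It remains to use $\sum_j\|x_n\cdot S_j\|_2^2=(x_n^*\mid\sum_jS_jS_j^*x_n^*)$. ∎

The following consequence replaces north–south dynamics.

**Corollary 2.4.** *If $\zeta$ is bounded and $\operatorname{supp}(\varphi_{x^*})\zeta=0$, then $\lim_\omega(x_n\zeta\mid Tx_n\zeta)=\varphi_{x,\beta_\zeta}(T)$ for all $T\in\mathcal T$.*

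*Proof.* Take $\eta_n=x_n\zeta$ and $S_1=1-\operatorname{supp}(\varphi_{x^*})$ in Lemma 2.3. This gives $\Lambda(\zeta)=0$. Now $V_\zeta^*V_\zeta$ is right multiplication by $\beta_\zeta$. ∎

## 3. Finiteness of the Ends

Consider the standard form $L^2(\mathcal B)$ as a left $M$-module. Choose vectors $\zeta_j$ such that the $V_{\zeta_j}$ are partial isometries with $\sum_jV_{\zeta_j}V_{\zeta_j}^*=1$. The canonical trace of the commutant of $M$ restricts, through the right action, to a faithful normal trace on $\mathcal B$:
$$\operatorname{Dim}(y)=\sum_j(\zeta_j\mid\zeta_jy)\qquad(y\in\mathcal B_+).$$
Let $\mathcal B_0$ be the largest summand on which $\operatorname{Dim}$ is semifinite. On the complementary summand, $\operatorname{Dim}$ is infinite on every nonzero positive element. We identify $L^2(\mathcal B_0)$ with $L^2(\mathcal B_0,\operatorname{Dim})$. A projection $p$ is called *finite* if $\operatorname{Dim}(p)<\infty$. It is then also a vector, and $\tau(\beta_p)=\operatorname{Dim}(p)$.

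The first lemma says that an invariant measure on the boundary must have a large atom.

**Lemma 3.1.** *Let $B\subset M$ be diffuse. Let $\xi\in L^2(\mathcal B)$ be a nonzero $B$-central vector such that $\beta_\xi$ is a projection. If $(\xi\mid\xi y)\le\varepsilon\operatorname{Dim}(y)$ for all $y\in\mathcal B_+$, then $\varepsilon\ge1/25$.*

*Proof.* For a finite set $F$ of indices put $\omega_F(y)=\sum_{j\in F}(\zeta_j\mid\zeta_jy)$. On the weak-$*$ compact set $\{0\le y\le1\}$, the functions $((\xi\mid\xi y)-\varepsilon\omega_F(y))^+$ decrease to $0$. By Dini's theorem they do so uniformly. Thus $(\xi\mid\xi\,\cdot\,)\le\varepsilon\omega_F+\omega'$, with $\omega'$ positive, normal and arbitrarily small. By the Radon–Nikodym lemma for the commutant, $\xi$ is a limit of vectors $\sum_{j\in F}S_j\zeta_j$ with $S_j\in\mathcal B$ and $\sum_jS_jS_j^*\le\varepsilon$.

Let $e=V_\xi V_\xi^*$ be the projection onto $\overline{M\xi}$. It commutes with the right action of $B$. Take a null sequence of unitaries $u_n\in B$, a bounded vector $\eta\perp M\xi$, and $a\in M\beta_\xi$. Apply Lemma 2.3 with $x_n=au_n$ and $\eta_n=\eta u_n$. Then $\Lambda(\xi)=(\eta\mid Ta\xi)$, so
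$$|(\eta\mid Ta\xi)|\le2\sqrt\varepsilon\,\|T\|\,\|\eta\|\,\|a\xi\|.$$
By Kaplansky's theorem, $\|[e,v]\|\le2\sqrt\varepsilon$ for all unitaries $v\in\mathcal B$. An injective algebra has Schwartz's property P [Con76, Ell78]. So there is a self-adjoint element of $\mathcal B'$ within $2\sqrt\varepsilon$ of $e$.

Suppose $\varepsilon<1/25$. Then a spectral projection $e'\in\mathcal B'$ of that element satisfies $\|e'-e\|\le4\sqrt\varepsilon<1$. Thus $e$ and $e'$ are equivalent in $M'$. Hence $e'$ is right multiplication by a projection $p$ with $\operatorname{Dim}(p)=\tau(\beta_\xi)=\|\xi\|^2$. We obtain
$$(1-4\sqrt\varepsilon)\|\xi\|\le\|\xi p\|\le\sqrt\varepsilon\,\|\xi\|,$$
a contradiction. ∎

**Proposition 3.2.** *Let $B\subset M$ be diffuse. There is a largest finite projection $z_B\in\mathcal B$ commuting with $B$, and $\beta_{z_B}\le25$. Every $B$-central normal positive functional on $\mathcal B$ is supported under $z_B$, as is every $B$-central element of $L^2(\mathcal B_0)$.*

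*Proof.* If $\zeta$ is $B$-central, then $\beta_\zeta$ commutes with $B$. For $c>0$, the vector $\xi=\beta_\zeta^{-1/2}1_{[c,\infty)}(\beta_\zeta)\zeta$ is then $B$-central, and $\beta_\xi$ is a projection.

If $\zeta\perp L^2(\mathcal B_0)$, the inequality in Lemma 3.1 holds for every $\varepsilon>0$. So $\zeta=0$, and $B$-central functionals live on $\mathcal B_0$.

If $\zeta=p$ is a finite projection commuting with $B$, the inequality holds with $\varepsilon=1/c$. So $\beta_p\le25$. These projections form an upward directed family, which therefore has a largest element.

Finally, a $B$-central functional on $\mathcal B_0$ has a density commuting with $B$. Its spectral projections away from $0$ are finite. The same applies to the absolute values of a $B$-central element of $L^2(\mathcal B_0)$ and of its adjoint. ∎

By maximality, $z_B$ commutes with $B'\cap M$. Also $z_Q\le z_B$ whenever $B\subset Q$.

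**Corollary 3.3.** *Let $B$ be diffuse and abelian, and let $x$ be a null sequence of unitaries of $B$.*

1. *For every projection $b\in B'\cap M$ we have $z_Bb=\operatorname{supp}(\varphi_{xb})\vee\operatorname{supp}(\varphi_{x^*b})$.*
2. *The algebra $P_B=M\cap\{z_B\}'$ is amenable.*

*Proof.* (1) The two functionals are $B$-central and vanish on $1-b$. So the join $z'$ of their supports commutes with $B$ and lies under $z_Bb$. The projection $\zeta=z_Bb-z'$ is a bounded vector, and $x_nb\zeta=\zeta x_n$. By Corollary 2.4 its vector functional equals $\varphi_{xb,\beta_\zeta}$, which is supported under $z'$. Hence $\zeta=0$.

(2) The state $\varphi_x$ extends $\tau$ and is supported under $z_B$. So $y\mapsto yz_B$ embeds $P_B$ normally into $z_B\mathcal Bz_B$, which is finite and injective. ∎

## 4. A Counting Theorem

This section is independent of the previous ones. Let $(Q,\tau)$ be a hyperfinite tracial von Neumann algebra and $\mathcal H$ a right $Q$-module, with $\rho(b)\zeta=\zeta b$. A vector is *right bounded* if $\|\zeta b\|\le C\|b\|_2$ for all $b\in Q$. We write $[\zeta]$ for the rank one operator $\zeta(\zeta\mid\cdot\,)$.

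An *instrument* is a finite family of maps $\sigma_j(Z)=\sum_\alpha a_{j\alpha}Za_{j\alpha}^*$, $j\in I$. We require that the $a_{j\alpha}$ be finite in number, commute with $Q$, and satisfy $\sum_{j,\alpha}a_{j\alpha}^*a_{j\alpha}=1$. We put $\sigma=\sum_j\sigma_j$, and define the Green operator $\mathcal G(Z)=\sum_{n\ge0}\sigma^n(Z)$.

One may think of $\sigma_j$ as the part of a flow that arrives from the direction $j$, and of the vectors $\eta u$ below as marked points.

**Theorem 4.1.** *For every $c>0$ there is a number $n(c)$, depending only on $c$, with the following property. Let $(\sigma_j)$ be an instrument. Let $Z$ be a finite sum of operators $[\zeta]$ with $\zeta$ right bounded, and assume $\mathcal G(Z)\le1$. Let $\eta$ be a right bounded unit vector such that $\mathcal G([\eta])$ is bounded. Then at most $n(c)$ indices $j$ satisfy*
$$\limsup_{u\to0}\ (\eta u\mid\sigma_j(\mathcal G(Z))\,\eta u)>c,$$
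*where $u$ tends weakly to $0$ in the unitary group of $Q$.*

We shall use the Lieb–Uhlmann inequality [Uhl77]. If $\Phi$ is completely positive and trace preserving, and $G,G'$ are positive trace class operators, then for bounded $X$

$$\|G'^{1/4}\Phi^*(X)G^{1/4}\|_2\le\|\Phi(G')^{1/4}X\,\Phi(G)^{1/4}\|_2. \tag{4.1}$$

In this section $\|\cdot\|_2$ denotes the Hilbert–Schmidt norm when applied to operators on Hilbert spaces.

**Reduction.** Let $I_0$ be the set of indices in the statement, assumed nonempty, and let $L$ be a large integer. For each $j\in I_0$ choose a set $\mathcal U_j$ of $L$ unitaries with $(\eta u\mid\sigma_j(\mathcal G(Z))\eta u)>c$, whose Gram matrix in $L^2(Q)$ has norm less than $2$. After a small perturbation, all these unitaries lie in a finite dimensional subalgebra. We replace $Q$ by that subalgebra.

Fix $\delta>0$ with $2\delta\|\mathcal G([\eta])\|\le1$, and put
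$$G_*=Z+\delta[\eta]+\frac{\delta}{L|I_0|}\sum_{j\in I_0}\sum_{u\in\mathcal U_j}[\eta u],\qquad G=\sum_{n\ge0}r^n\sigma^n(G_*),\qquad G_j=r\sigma_j(G).$$
We choose $r<1$ so close to $1$ that $(\eta u\mid G_j\eta u)>c$ for $j\in I_0$ and $u\in\mathcal U_j$. With $I_*=I\sqcup\{*\}$, we have
$$0\le G\le2,\qquad G=\sum_{j\in I_*}G_j,\qquad(1-r)\operatorname{Tr}G=\operatorname{Tr}G_*.$$
From now on $C$ denotes constants independent of $L$ and of the choices made for a given $L$. In particular $\operatorname{Tr}(G_*\rho(b)^*\rho(b))\le C\tau(b^*b)$.

**Modular averages.** For $j\in I_*$ put $g_{j,t}=G^{-it}G_j^{it}$, where imaginary powers act as the identity on kernels. Write $G_j^{1/2}=G^{1/2}k_j$ with $k_j=G^{-1/2}G_j^{1/2}$, so that $\sum_jk_jk_j^*\le1$. The function $t\mapsto g_{j,t}G_j=G^{1/2-it}k_jG_j^{1/2+it}$ is Lipschitz with an absolute constant. So there is a centered Gaussian density $\gamma$, depending only on $c$, such that $K_j=\int g_{j,t}\gamma(t)\,dt$ satisfies

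$$\|K_jG_j-G_j\|\le c/4. \tag{4.2}$$

Testing on eigenvectors of $G$ and $G_j$ and shifting the contour gives
$$K_j\operatorname{supp}(G_j)=\int G^{-it}k_jG_j^{it}\,\gamma(t-i/2)\,dt.$$
For each $t$, the row $(G^{-it}k_jG_j^{it})_j$ is a contraction. Therefore

$$\sum_jK_j\operatorname{supp}(G_j)K_j^*\le A:=\Big(\int|\gamma(t-i/2)|\,dt\Big)^2. \tag{4.3}$$

The constant $A$ depends only on $c$.

Put $\varepsilon=L^{-1/3}$ and $\nu=(1-\varepsilon)\delta_0+\varepsilon\gamma$. Define isometries $W_j:\mathcal H\to L^2(\nu)\otimes\mathcal H$ by $(W_j\zeta)(t)=g_{j,t}\zeta$. Since $g_{j,t}G_jg_{j,t}^*=G^{-it}G_jG^{it}$, we have

$$\sum_{j\in I_*}g_{j,t}G_jg_{j,t}^*=G. \tag{4.4}$$

Let $\mathcal E=\bigoplus_{j\in I,\alpha}L^2(\nu)$ and $\tilde{\mathcal H}=\bigoplus_{n\ge0}\mathcal E^{\otimes n}\otimes\mathcal H$, with $Q$ acting on the last factor. Then $\tilde{\mathcal H}=\mathcal H\oplus\bigoplus_{j,\alpha}L^2(\nu)\otimes\tilde{\mathcal H}$. The recursion

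$$U\zeta=\sqrt{1-r}\,\zeta\ \oplus\ \bigoplus_{j\in I,\alpha}\sqrt r\,(1\otimes U)W_ja_{j\alpha}\zeta \tag{4.5}$$

defines an isometry $U:\mathcal H\to\tilde{\mathcal H}$, whose $n$-th component has squared norm $(1-r)r^n\|\zeta\|^2$. We put $\tilde\eta=U\eta$. The map $U$ does not commute with $Q$, but the next two lemmata show that it is close enough to doing so.

**Lemma 4.2.** *We have $\|\tilde\eta b\|\le C\tau(b^*b)^{1/2}$ for all $b\in Q$.*

*Proof.* Let $b\ge0$ and $\Omega=U^*\rho(b)U$. By (4.5) and (4.4),
$$\operatorname{Tr}(\Omega G)=(1-r)\operatorname{Tr}(\rho(b)G)+\int\operatorname{Tr}\big(\Omega\,(G-g_{*,t}G_*g_{*,t}^*)\big)\,d\nu(t).$$
Moreover $(1-r)\operatorname{Tr}(\rho(b)G)=\operatorname{Tr}(\rho(b)G_*)\le C\tau(b)$. Keeping only the atom of $\nu$ at $0$, we get $(1-\varepsilon)\delta\,(\tilde\eta\mid\tilde\eta b)\le C\tau(b)$. ∎

**Lemma 4.3.** *As $L\to\infty$, $\|U^*(\tilde\eta u)-\eta u\|\to0$ uniformly over $u\in\bigcup_j\mathcal U_j$.*

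*Proof.* A prime denotes conjugation by $\rho(u)$, as in $G'=\rho(u)^*G\rho(u)$. Put $\Omega=\rho(u)^*U^*\rho(u)U$. This is a contraction, so it suffices to show that $(\eta\mid\Omega\eta)\to1$. For $j\in I_*$ put
$$X_j=1-\int g_{j,t}'^{\,*}\,\Omega\,g_{j,t}\,d\nu(t),\qquad y_j=G_j'^{1/4}X_jG_j^{1/4}.$$
Put also $a=G'^{1/4}G^{1/4}$ and $y=G'^{1/4}(1-\Omega)G^{1/4}$.

By (4.5), $1-\Omega=r\sum_{j\in I}\sigma_j^*(X_j)$. Apply (4.1) to $\Phi=\bigoplus_{j\in I}\sigma_j$, first with $(X_j)$ and then with the identity. This gives

$$\|y\|_2^2\le\sum_{j\in I}\|y_j\|_2^2,\qquad r\|a\|_2^2\le\sum_{j\in I}\|G_j'^{1/4}G_j^{1/4}\|_2^2. \tag{4.6}$$

For $0\le\operatorname{Re}z\le1/2$ consider the following map on Hilbert–Schmidt operators, with powers taken on supports:
$$\mathsf R_z(Y)=\big(G_j'^{\,z}\,G'^{-z}\,Y\,G^{z-1/2}\,G_j^{1/2-z}\big)_{j\in I_*}.$$
We first define it on matrices $Y$ with finitely many entries in eigenbases of $G'$ and $G$. It is contractive on both boundary lines, because $\sum_jG_j=G$ and $\sum_jG_j'=G'$. By the maximum principle it extends to an analytic family of contractions on the open strip. Moreover
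$$\mathsf R_{1/4-it}(G'^{1/4}XG^{1/4})=\big(G_j'^{1/4}\,g_{j,t}'^{\,*}Xg_{j,t}\,G_j^{1/4}\big)_j.$$

Put $\mathsf R=\mathsf R_{1/4}$ and $\mathsf D=(1-\mathsf R^*\mathsf R)^{1/2}$. The variable $w=\tan\pi(z-1/4)$ maps the strip onto the unit disc, and $|w|=\tanh\pi|t|$ at $z=1/4-it$. We need two estimates.

- The $H^2$ norm of $w\mapsto(\mathsf R_z-\mathsf R)Y$ is at most $\|\mathsf DY\|_2$. Hence $\|(\mathsf R_z-\mathsf R)Y\|_2\le(1-|w|^2)^{-1/2}\|\mathsf DY\|_2$.
- The function $1-\mathsf R^*\mathsf R_z$ has positive real part, and equals $\mathsf D^2$ at $w=0$. Its Herglotz representation gives $|(\mathsf RY\mid(\mathsf R_z-\mathsf R)Y')|\le2(1-|w|)^{-1}\|\mathsf DY\|_2\|\mathsf DY'\|_2$.

Both constants are $O(e^{2\pi|t|})$. So $\mathsf E=\int(\mathsf R_{1/4-it}-\mathsf R)\gamma(t)\,dt$ satisfies
$$\|\mathsf EY\|_2\le C\|\mathsf DY\|_2,\qquad|(\mathsf RY\mid\mathsf EY')|\le C\|\mathsf DY\|_2\|\mathsf DY'\|_2.$$

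Now $(y_j)_{j\in I_*}=\mathsf Ry-\varepsilon\mathsf E(a-y)$. For small $\varepsilon$ this yields
$$\begin{aligned}\sum_{j\in I_*}\|y_j\|_2^2&\le\|y\|_2^2-\|\mathsf Dy\|_2^2+C\varepsilon\|\mathsf Dy\|_2\|\mathsf D(a-y)\|_2+C\varepsilon^2\|\mathsf D(a-y)\|_2^2\\&\le\|y\|_2^2+C\varepsilon^2\|\mathsf Da\|_2^2.\end{aligned}$$
By the second inequality in (4.6), $\|\mathsf Da\|_2^2\le(1-r)\|a\|_2^2\le\operatorname{Tr}G_*\le C$. By the first one we conclude that $\|y_*\|_2\le C\varepsilon$.

Finally, $G_*\ge\delta[\eta]$ and $G_*'\ge\delta(L|I_0|)^{-1}[\eta]$. Since the square root is operator monotone, $\eta=G_*^{1/4}\eta_1=G_*'^{1/4}\eta_2$ with $\|\eta_1\|\le C$ and $\|\eta_2\|\le CL^{1/4}$. Hence
$$|(\eta\mid X_*\eta)|\le C\varepsilon L^{1/4}=CL^{-1/12}.$$
As $\|X_*-(1-\Omega)\|\le2\varepsilon$, the lemma follows. ∎

**The potential.** Let $(b)$ be an orthonormal basis of $L^2(Q)$. On any right $Q$-module put $\mathbb E(X)=\sum_b\rho(b)^*X\rho(b)$. This does not depend on the basis. It is a bimodule map onto the commutant of $Q$, and $\mathbb E(X)\ge X$ for $X\ge0$, since the basis may contain $1$. The trace $\operatorname{Tr}_Q=\operatorname{Tr}(\mathbb E(1)^{-1}\,\cdot\,)$ on the commutant satisfies $\operatorname{Tr}_Q\circ\,\mathbb E=\operatorname{Tr}$. We write $\mathbf Y$ for the column $(Y\rho(b))_b$, so that $\mathbf Y^*\mathbf Y=\mathbb E(Y^*Y)$.

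For a positive trace class operator $X$, let $h=\mathbb E(X^2)^{1/2}$. Since $X^2\le h^2$, we can write $X=Yh$ with $Y=Y\operatorname{supp}(h)$. Then $\mathbb E(Y^*Y)=\operatorname{supp}(h)$, and $Y$ is a contraction with the same closed range as $X$. Put
$$F(X)=\operatorname{Tr}_Q(h)=\operatorname{Tr}(Y^*X).$$
If $\mathbb E(Y'^*Y')\le1$, then $\|Y'h^{1/2}\|_2^2\le F(X)$. Expanding a square gives

$$\|(Y-Y')h^{1/2}\|_2^2\le2F(X)-2\operatorname{Re}\operatorname{Tr}(Y'^*X). \tag{4.7}$$

We apply this construction to
$$\tilde G=UGU^*\quad\text{and}\quad\tilde G_j=(1\otimes U)W_jG_jW_j^*(1\otimes U)^*,$$
obtaining pairs $(h,Y)$ and $(h_j,Y_j)$. On $L^2(\nu)\otimes\tilde{\mathcal H}$ we write $Y$ for $1\otimes Y$. The next inequality takes the place of the count of branch points.

**Lemma 4.4.** *We have $\sum_{j\in I}\|(Y_j-Y)h_j^{1/2}\|_2^2\le2\operatorname{Tr}G_*$.*

*Proof.* Apply (4.7) to $\tilde G$ and $Y'=0\oplus\bigoplus_{j,\alpha}Y_j$. By (4.5) this gives $\sum_{j\in I}F(\tilde G_j)\le F(\tilde G)$.

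By (4.4), the partial traces of the $\tilde G_j$ over $L^2(\nu)$, for $j\in I_*$, add up to $\tilde G$. Hence
$$\sum_{j\in I}\operatorname{Re}\operatorname{Tr}(Y^*\tilde G_j)\ge F(\tilde G)-\operatorname{Tr}G_*.$$
Now apply (4.7) to each $\tilde G_j$ with $Y'=Y$, and sum over $j\in I$. ∎

*Proof of Theorem 4.1.* Fix $j\in I_0$. For $u\in\mathcal U_j$ let $\zeta_u=(1\otimes U)W_j(\eta u)$, a unit vector. Put
$$\chi=\frac1L\sum_{u\in\mathcal U_j}(Y_j^*\zeta_u)u^*,\qquad\zeta=h_j\chi=\frac1L\sum_{u\in\mathcal U_j}(\tilde G_j\zeta_u)u^*.$$
Then $\|\zeta\|\le2$. For any vector $\zeta'$, the bound on the Gram matrix of $\mathcal U_j$ gives
$$\sum_u\|Y_j(\zeta'u)\|^2\le2\|\mathbf Y_j\zeta'\|^2\le2\|\zeta'\|^2.$$
Hence $\|\chi\|\le\sqrt{2/L}$, and so $\|h_j^{1/2}\chi\|\le2L^{-1/4}$.

Let $\psi=\varepsilon^{-1}1_{t\ne0}\in L^2(\nu)$ and $\xi=\psi\otimes\tilde\eta$. We have $(\psi^*\otimes1)W_j=K_j$, so
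$$(\xi\mid\zeta)=\frac1L\sum_u\big(U^*(\tilde\eta u)\mid K_jG_j\,\eta u\big).$$
By Lemma 4.3 and (4.2), the real part of this number is at least $3c/4-o(1)$.

The partial trace of $\tilde G_j$ is at most $\tilde G$, and $\operatorname{supp}(h)$ dominates $\operatorname{supp}(\tilde G)$ and commutes with $Q$. So $\zeta\in L^2(\nu)\otimes\operatorname{supp}(h)\tilde{\mathcal H}$, and $(\xi\mid\zeta)=(\mathbf Y\xi\mid\mathbf Y\zeta)$.

We now replace the second $\mathbf Y$ by $\mathbf Y_j$. The error is $(\xi\mid m\,h_j^{1/2}\chi)$, where $m=\mathbf Y^*(\mathbf Y_j-\mathbf Y)h_j^{1/2}$ commutes with $Q$. Lemma 4.4 gives $\operatorname{Tr}_Q(m^*m)\le C$. Lemma 4.2 gives $\|\mathbb E([\xi])\|\le C\|\psi\|^2=C/\varepsilon$. Thus
$$\|m^*\xi\|^2=\operatorname{Tr}_Q\big(mm^*\,\mathbb E([\xi])\big)\le C/\varepsilon.$$
The error is therefore at most $C\varepsilon^{-1/2}L^{-1/4}=CL^{-1/12}$. For large $L$ we obtain $|(\mathbf Y\xi\mid\mathbf Y_j\zeta)|\ge c/2$.

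The components of $\mathbf Y_j\zeta$ lie in the closed range of $\tilde G_j$, which is the range of the partial isometry $(1\otimes U)W_j\operatorname{supp}(G_j)$. Since $\|\mathbf Y_j\zeta\|\le2$, it follows that
$$\frac{c^2}{16}\le\sum_b\|\operatorname{supp}(G_j)K_j^*U^*Y(\tilde\eta b)\|^2.$$
We sum over $j\in I_0$ and use (4.3) together with $\|\mathbf Y\tilde\eta\|\le1$. This gives $|I_0|\le16A/c^2$. ∎

## 5. Tightness at Infinity

In this section $Q\subset M$ is diffuse and amenable. Let $(\mathcal H,\xi)$ be the GNS representation of $B(H)$ for a hypertrace of $Q$. The formula $(X\xi)b=X\lambda(b)\xi$ makes $\mathcal H$ a right $Q$-module, in which all vectors $X\xi$ are right bounded.

As $Q$ is diffuse, compact operators act as $0$ on $\mathcal H$. In particular $\sum_\alpha t_\alpha^*t_\alpha=1$ on $\mathcal H$. The map $V=V_\xi:H\to\mathcal H$ is an isometry commuting with the right actions of $Q$. By Lemma 2.2, $\overline{\mathcal T\xi}$ is a normal representation of $\mathcal T$.

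For $\eta\in\mathcal H$ we define $D_\eta e_w=t_w\eta$, so that $t_vD_\eta=D_\eta\ell_v$. We write $D=D_\xi$. A *cylinder projection* is a diagonal projection of $\mathcal F$ that depends only on a bounded number of initial letters. In the quantum case we use only the cylinder projection $1$. In both cases, therefore, cylinder projections commute with $\iota\iota^*$.

**Lemma 5.1.**

1. *If $\eta$ is a bounded vector, then $D_\eta$ is bounded, and $D_\eta=D_\eta\iota\iota^*$.*
2. *For $T\in\mathcal T$, the operator $TV-VT$ lies in the closed span $\mathcal X$ of the compact operators and the operators $aD\chi\iota b$, where $a,b\in\mathcal T$ and $\chi$ is a cylinder projection.*

*Proof. Hyperbolic groups.* We have $t_w=0$ unless $w$ is normal, and
$$t_{w(g)}=1_{\Omega_g}\lambda(g),\qquad\Omega_g=\{y:w(y^{-1})w(g)\text{ is normal}\}.$$
Since the language is regular, only finitely many sets $\Omega$ occur as $\Omega_g$. So $D_\eta\iota=\sum_\Omega1_\Omega V_\eta1_{\{g:\Omega_g=\Omega\}}$, which proves (1).

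Let $h,h'\in C(\bar\Gamma)$ have disjoint supports. There is $r$ such that every geodesic from $\operatorname{supp}h'$ to $\operatorname{supp}h$ meets $B_r$. Take $g\in\operatorname{supp}h'$ and $y$ with $gy\in\operatorname{supp}h$. As $g'$ runs over the elements represented by suffixes of $w(y^{-1})$, the point $gg'^{-1}$ runs along a geodesic from $g$ to $gy$. Decomposing according to its first point $v$ in $B_r$ gives
$$hVh'=\sum_{v\in B_r}h\lambda(v)\,D\,\chi_v\,\iota\,\lambda(v)^{-1}h'.$$
Here $\chi_v$ selects the words with no nonempty prefix $w$ such that $vw\in B_r$. For geodesic words only prefixes of length at most $2r$ matter, so we may take $\chi_v$ to be a cylinder projection. Thus $hVh'\in\mathcal X$.

Now let $f\in C(\bar\Gamma)$ be real. Take a partition of unity $(h_n)$ in $C(\bar\Gamma)$, with $h_n$ supported where $|f-n\varepsilon|\le\varepsilon$. The terms $h_n(fV-Vf)h_{n'}$ with $|n-n'|\ge3$ belong to $\mathcal X$. For each fixed difference $n-n'$ with $|n-n'|\le2$, the sum of the terms has norm at most $4\varepsilon$. So $fV-Vf\in\mathcal X$. Since $V$ commutes with $\lambda(\Gamma)$, this proves (2).

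*Free quantum groups.* The space $p_aH$ is invariant under complex conjugation of coordinates and reversal of tensor factors. So $\sum_wy_wt_w=0$ for $y\perp H$, and $D_\eta=D_\eta\iota\iota^*$. We regard $D_\eta$ as a map on $\mathcal A$.

Let $j\to\infty$ in (1.3) and (1.4). For $x\in p_kH$ we obtain, modulo compact operators,
$$\lambda(x)=\frac{\mathsf b_k}{\sqrt{1-q^2}}\sum_{i+a=k}\frac1{\mathsf q_i\mathsf q_a}\sum_{|v|=i,\,|w|=a}x_{vw}\,s_vt_w.$$
For a linear map $X:\mathcal A\to\mathcal H$ put $\Sigma(X)=\sum_\alpha s_\alpha Xt_\alpha$. The map $\Sigma$ is locally nilpotent, and it is a contraction on $B(H,\mathcal H)$. Put
$$V'=V_\eta\sum_k\frac{\sqrt{1-q^2}}{\mathsf b_k}\,p_k,\qquad D'=D_\eta\sum_a\frac1{\mathsf q_a}\,p_a.$$
The formula above says that $V'=\sum_i\mathsf q_i^{-1}\Sigma^i(D')$. Euler's identity $\sum_iz^i/\mathsf q_i=\prod_{n\ge0}(1-q^{2n}z)^{-1}$ then gives
$$D'=\prod_{n\ge0}(1-q^{2n}\Sigma)(V').$$
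This is bounded, which proves (1).

For $\eta=\xi$ we also get $(1-\Sigma)V'=\prod_{n\ge1}(1-q^{2n}\Sigma)^{-1}(D')\in\mathcal X$. Modulo compact operators, $V'$ is a nonzero multiple of $V$. Hence $V-\Sigma^n(V)\in\mathcal X$ for all $n$.

Put $V_R=R^{-1}\sum_{R\le n<2R}\Sigma^n(V)$. Viewing $S_R$ as a column with entries in $\mathcal T$, we have $V_R=S_R^*(1\otimes V)S_R$. By (1.5), $\|TV_R-V_RT\|\to0$. Therefore
$$TV-VT=\lim_R\big(T(V-V_R)-(V-V_R)T\big)\in\mathcal X.\qquad∎$$

**Notation 5.2.** A bounded family $(y_u)$ in $H$, indexed by the unitaries of $Q$, is *tight* if for every $c>0$ there is $n$ with the following property. For any finite family $T_j\in\mathcal T_+$ with $\sum_jT_j\le1$, at most $n$ indices satisfy $\limsup_{u\to0}(y_u\mid T_jy_u)>c$.

Tightness is preserved by sums, by uniform limits, and by multiplication by an element of $\mathcal T$. A family tending to $0$ in norm as $u\to0$ is tight. For $T\in\mathcal T$ we put $\hat T=V^*T\xi\in H$.

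**Proposition 5.3.** *For every $T\in\mathcal T$, the family $y_u=Tu-\hat Tu$ is tight.*

*Proof.* We have $y_u=-(T^*V-VT^*)^*(\xi u)$. By Lemma 5.1(2) it suffices to treat the families
$$y_u=\iota^*\chi D^*(\eta u),\qquad\eta\in\mathcal T\xi.$$
The right action of $Q$ on $\overline{\mathcal T\xi}$ commutes with $M$. Multiplying $\eta$ by a spectral projection of $\beta_\eta$, we may thus assume that $\eta$ is both bounded and right bounded.

Let $(T_j)$ be as in Notation 5.2. Put $X_j=\chi\iota T_j\iota^*\chi$, and add one more operator $X_0=1-\sum_jX_j$. The maps
$$\sigma_j(Z)=\frac1R\sum_{R\le|v|,|v'|<2R}(X_j)_{v,v'}\,t_vZt_{v'}^*$$
form an instrument on $\mathcal H$, and $\sigma_j(DD^*)=DX_j^{[R]}D^*$.

Let $Z=D\phi_RD^*=DD^*-\sigma(DD^*)$. It is a finite positive combination of the operators $[t_w\xi]$. We have $\sigma^n(DD^*)\le D1_{\{|w|\ge nR\}}D^*$, which tends strongly to $0$. So $\mathcal G(Z)=DD^*$. In the same way $\mathcal G([\eta])\le D_\eta D_\eta^*$.

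After normalization, Theorem 4.1 applies. It bounds the number of indices with
$$\limsup_{u\to0}\ (D^*(\eta u)\mid X_j^{[R]}D^*(\eta u))>c$$
in terms of $c$, $\|D\|$ and $\|\eta\|$ only. In particular the bound depends neither on $R$ nor on $(T_j)$.

For large $R$ we have $X_j^{[R]}=\chi(\iota T_j\iota^*)^{[R]}\chi$. The scalar product above is then $(y_u\mid\iota^*(\iota T_j\iota^*)^{[R]}\iota\,y_u)$. Since $y_u\to0$ weakly, Proposition 1.2(4) concludes the proof. ∎

## 6. Comparison of the Ends

We keep $Q$, $\xi$ and $\hat T$ as in Section 5. We fix a diffuse abelian subalgebra $B\subset Q$ and write $z=z_B$. The functional of $\xi$ on $\mathcal B$ is $Q$-central, so it is supported under $z_Q\le z$.

For $T\in\mathcal T$ and a bounded vector $\zeta\in L^2(\mathcal B_0)$, put $\Delta_T\zeta=T\zeta-V_\zeta\hat T$. This commutes with right multiplication by $\mathcal B$, and

$$\|\Delta_T\zeta-(T-a)\zeta\|\le\|V_\zeta\|\,\|\hat T-a\|_2\qquad(a\in\mathcal A). \tag{6.1}$$

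We call a subset of $L^2(\mathcal B_0)$ *confined* if for every $\varepsilon>0$ there is a finite projection $f$ such that $\|(1-f)\zeta\|\le\varepsilon$ for all $\zeta$ in the subset. This property is preserved by sums, by uniform approximation, and by right multiplication by an element of $\mathcal B$.

**Lemma 6.1.** *For every $T\in\mathcal T$, the set $\{\Delta_T(vz):v\in\mathcal U(Q)\}$ is confined.*

*Proof.* Let $x$ be a null sequence of unitaries of $B$. Let $k_+,k_-$ be the densities of $\varphi_x,\varphi_{x^*}$ with respect to $\operatorname{Dim}$. Put $\zeta_v=\Delta_T(vk_+^{1/2})$, and let $(y_u)$ be the family of Proposition 5.3. By (6.1),
$$\|S\zeta_v\|=\lim_\omega\|Sy_{vx_n}\|\qquad(S\in\mathcal T).$$

Suppose that $\{\zeta_v\}$ is not confined. By induction we find $\varepsilon>0$, pairwise orthogonal finite projections $f_j$, and unitaries $v_j$ with $\|f_j\zeta_{v_j}\|>\varepsilon$. For any $n$, Kaplansky's theorem then gives $S_1,\dots,S_n\in\mathcal T$ with $\sum_jS_j^*S_j\le1$ and $\|S_j\zeta_{v_j}\|>\varepsilon$. This contradicts tightness. The same argument applies to $k_-$.

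By Corollary 3.3(1), $k=k_++k_-$ has support $z$. The element $z_\varepsilon=k(k+\varepsilon)^{-1}$ has the form $k_+^{1/2}S_++k_-^{1/2}S_-$ with $S_\pm\in\mathcal B$. So $\{\Delta_T(vz_\varepsilon)\}$ is confined. Finally $\|z-z_\varepsilon\|_2\to0$, and $\|V_{v(z-z_\varepsilon)}\|\le5$ by Proposition 3.2. By (6.1), $\Delta_T(vz_\varepsilon)\to\Delta_T(vz)$ uniformly in $v$. ∎

**Theorem 6.2.** *We have $z_B=z_Q$.*

*Proof.* For $v\in\mathcal U(Q)$ consider now the vector
$$\zeta_v=(1-z)vz=vz-z\cdot vz.$$
It is bounded, with $\|V_{\zeta_v}\|\le10$. Let $b\in M$ be the join of the supports of the densities $\beta_{\zeta_v}$. Since $w\zeta_v=\zeta_{wv}$ for $w\in\mathcal U(B)$, we have $b\in B'\cap M$.

**Step 1: a sequence pushing the $\zeta_v$ to infinity.** Let $(v_m)$ be dense in $\mathcal U(Q)$ and put $k=\sum_m2^{-m}\zeta_{v_m}\zeta_{v_m}^*$. Its support commutes with $B$ and is orthogonal to $z$. Let $k_0$ be an injective positive trace class operator on $H$.

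Consider the closed convex hull of the pairs $(wkw^*,wk_0w^*)$, $w\in\mathcal U(B)$, in the sum of $L^2(\mathcal B_0)$ and the space of Hilbert–Schmidt operators on $H$. Its element of minimal norm is $B$-central. It is therefore $0$, by Proposition 3.2 and because $B$ is diffuse. Hence there are $x_n\in\mathcal U(B)$ with
$$\operatorname{Dim}(x_nkx_n^*k)\to0,\qquad\operatorname{Tr}(x_nk_0x_n^*k_0)\to0.$$
The second limit shows that $x=(x_n)$ is a null sequence. The first says that $\|k^{1/2}x_nk^{1/2}\|_2\to0$. Now $y\operatorname{supp}(k)$ lies in the closure of $\mathcal Bk^{1/2}$ for $y\in\mathcal B_0\cap L^2(\mathcal B_0)$, and $\zeta_v$ lies in the closure of $k^{1/2}\mathcal B$. Therefore

$$\|yx_n\zeta_v\|\to0\qquad(y\in\mathcal B_0\cap L^2(\mathcal B_0),\ v\in\mathcal U(Q)). \tag{6.2}$$

The same holds for $x^*$.

**Step 2: the inequality $zb\le z_Q$.** Fix $v$ and $T\in\mathcal T$. Since $x_n\zeta_v=x_nvz-x_nz\cdot vz$, Lemma 6.1 shows that the sequence $\Delta_T(x_n\zeta_v)$ is confined. By (6.1) and (6.2), $\|f\Delta_T(x_n\zeta_v)\|\to0$ for every finite projection $f$. Hence $\Delta_T(x_n\zeta_v)\to0$, and
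$$\limsup_n\|Tx_n\zeta_v\|\le10\|\hat T\|_2\le10\|T\xi\|.$$
We have $z\zeta_v=0$, so Corollary 2.4 applies. It gives $\varphi_{x,\beta_{\zeta_v}}(T^*T)\le100\|T\xi\|^2$ for all $T\in\mathcal T$. In particular $\varphi_{x,\beta_{\zeta_v}}(1-z_Q)=0$.

The map $\beta\mapsto\varphi_{x,\beta}(1-z_Q)$ is a positive functional on $M$ dominated by $\tau$. It vanishes on every $\beta_{\zeta_v}$, hence on $b$. So $\varphi_{xb}$ is supported under $z_Q$, and likewise $\varphi_{x^*b}$. Corollary 3.3(1) now gives $zb\le z_Q$.

**Step 3: conclusion.** Let $p=z-z_Q$. By Step 2, $bp=0$, so that $\beta_p\le25(1-b)$. By the definition of $b$, we have $(1-b)(1-z)vp=0$ for every $v\in\mathcal U(Q)$. Therefore
$$\tau(\beta_p\,v\beta_pv^*)\le25\|(1-b)vp\|_2^2\le25\|zvp\|_2^2=25\operatorname{Dim}(z\,vpv^*).$$
Let $(\beta',p')$ be the element of minimal norm in the closed convex hull of the pairs $(v\beta_pv^*,vpv^*)$ in $H\oplus L^2(\mathcal B_0)$. Then $\beta'=E_{Q'\cap M}(\beta_p)$. The element $p'$ is $Q$-central and supported under $1-z_Q$, so $p'=0$ by Proposition 3.2.

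The inequality passes to the closed convex hull and gives $\|\beta'\|_2^2=\tau(\beta_p\beta')\le0$. Thus $\operatorname{Dim}(p)=\tau(\beta_p)=\tau(\beta')=0$. ∎

**Proof of Theorem A.** Let $(Q_i)$ be amenable subalgebras of $M$ with diffuse intersection, and choose a diffuse abelian subalgebra $B$ of that intersection. By Theorem 6.2, $z_B=z_{Q_i}$ commutes with $Q_i$ for every $i$. So all the $Q_i$ are contained in $P_B$, which is amenable by Corollary 3.3(2).

For the last assertion, apply this to the family of all amenable subalgebras containing a given diffuse amenable one. ∎
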